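\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\girth}{\operatorname{girth}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\title{The girth of random Cayley graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic girth of random $d$-regular Cayley graphs of
a simple group $G$ of any fixed Lie type, when
$\log\log|G|\ll\log d\ll\log|G|$. It is $\frac{h}{h+1}\log_{d-1}|G|$,
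where $h$ is the Coxeter number. In this range of degrees this replaces the
constant $1/\dim G$ of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag by
the optimal one. The proof rests on a sharp inequality for the solution
variety of an arbitrary word. For the symmetric group we show that the
girth has order $\log_{d-1}|S_n|$ once $\log d\ge n^{1/2+\eps}$. The case
of fixed degree remains open.
\end{abstract}

\maketitle

\section{Introduction}

A $d$-regular graph on $N$ vertices has girth at most about
$2\log_{d-1}N$, and Erd\H os and Sachs \cite{ES} showed that about
$\log_{d-1}N$ can be attained. This paper asks how close a random Cayley
graph comes to these values.

\subsection*{Random Cayley graphs}
Let $G$ be a finite group, let $d=2k\ge4$, and let $g_1,\dots,g_k$ be
independent uniform elements of $G$. We write $\girth(G,d)$ for the girth
of their Cayley graph, counting loops and double edges as cycles. Thus it
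is the least length of a non-trivial reduced word $w$ with
$w(g_1,\dots,g_k)=1$. The degree may depend on the group. We abbreviate
``with probability tending to one'' to a.a.s., and $a\ll b$ means $a=o(b)$.

Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag \cite[Theorem 4]{GHSSV}
proved that for simple groups of fixed Lie type and rank, a.a.s.
\begin{equation}\label{old}
\girth(G,d)\ge(\gamma-o(1))\log_{d-1}|G|,\qquad \gamma=1/\dim\bG,
\end{equation}
where $\bG$ is the underlying algebraic group. They left open the right
value of $\gamma$. For the symmetric group they stated a lower bound of
order $(\log_{d-1}|S_n|)^{1/2}$ and conjectured logarithmic girth.
Eberhard \cite{Eb} found a gap in that proof and established a bound of
order $(n/\log d)^{1/3}$. For classical groups of large dimension $n$ and
fixed $d$, Liebeck and Shalev \cite{LS} obtained a lower bound of order $n$.

\subsection*{Results in this paper}
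Fix an irreducible root system $\Phi$ of rank $r$ and Coxeter number $h$.
Let $\bG$ be the adjoint simple algebraic group of this type over
$\overline{\mathbb F}_p$, so that
\[
|\Phi|=rh,\qquad \dim\bG=r(h+1).
\]
Let $F$ be a Steinberg endomorphism of $\bG$. We let $G=G(q)$ be the
associated finite simple group, or any group between it and $\bG^F$.
Twisted groups are allowed, and $p$ may vary with $q$. We normalize $q$ so
that $|G|$ has order $q^{\dim\bG}$; for the Suzuki and Ree groups the field
then has $q^2$ elements.

\begin{theorem}\label{t:lie}
Let $q\to\infty$. For any $d=d(q)$, a.a.s.
\begin{equation}\label{lower}
\girth(G,d)\ge\frac{|\Phi|\log q}{\log d+|\Phi|\log\log q},
\end{equation}
and if $d\ge(\log q)^3$ then a.a.s.
\begin{equation}\label{upper}
\girth(G,d)\le\frac{|\Phi|\log q}{\log d-2\log\log q}+h.
\end{equation}
In particular, if $\log\log q\ll\log d\ll\log q$, then a.a.s.
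\[
\girth(G,d)=\Big(\frac h{h+1}+o(1)\Big)\log_{d-1}|G|.
\]
\end{theorem}

For $\PSL_n(q)$ the constant rises from $1/(n^2-1)$ to $n/(n+1)$, and for
$E_8(q)$ from $1/248$ to $30/31$. It approaches the Erd\H os--Sachs value
$1$ as the rank grows, but never reaches it. The bound \eqref{lower}
improves on \eqref{old} as soon as $d\ge(\log q)^{2+\eps}$. For fixed $d$
it gives no improvement; see Section \ref{fixed}.

The geometric input to \eqref{old} is that the equation $w=1$ defines a
proper subvariety. We replace this by the following inequality, which
holds over any algebraically closed field.

\begin{theorem}\label{t:codim}
Let $w(x_1,\dots,x_s)$ be a non-trivial cyclically reduced word in which
$x_j^{\pm1}$ occurs $m_j$ times. Let $Z\subset\bG^s$ be an irreducible
closed subvariety on which $w=1$. Let $Z_j\subset\bG^j$ be the closure of
its projection to the first $j$ coordinates, and put $c_j=\codim Z_j$ and
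$c_0=0$. Then
\[
\sum_{j=1}^s m_j\,(c_j-c_{j-1})\ge|\Phi|.
\]
\end{theorem}

Equality holds for $w=x^h$ and the class of a Coxeter element. The case of
a power word $x^m$ is known: see Lawther \cite{La}, who studied the
dimension of its solution variety, and Reeder \cite{Re}.

If no letter occurs more than $m$ times, Theorem \ref{t:codim} gives
$\codim Z\ge|\Phi|/m$. With Lemma \ref{l:count} below, it follows that
\[
P(w=1\text{ in }G)=O_{w,\Phi}\big(|G|^{-\frac{h}{(h+1)m}}\big).
\]
For words of length $\ell$ and classical groups of large rank, Liebeck and
Shalev \cite{LS} proved the bound $|G|^{-1/((2+\eps)\ell)}$ and asked
whether $2$ can be replaced by $1$. The answer is therefore yes when $q$ is
large in terms of $\ell$ and the rank.

The same way of counting words applies to the symmetric group, although
the degree must be much larger.

\begin{theorem}\label{t:sym}
Fix $0<\eps\le1/2$, and let $n\to\infty$ with $\log d\ge n^{1/2+\eps}$.
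Then a.a.s.
\[
\frac{\eps}{100}\log_{d-1}|S_n|\le\girth(S_n,d)
\le(1+o(1))\log_{d-1}|S_n|+1 .
\]
\end{theorem}

Section \ref{union} sets up the counting. Theorem \ref{t:sym} is proved in
Section \ref{sym}, and Theorems \ref{t:lie} and \ref{t:codim} in Section
\ref{lie}. These two sections are independent of each other.

\section{A union bound over patterns}\label{union}

The arguments in \cite{GHSSV,Eb,LS} multiply the number of words by the
largest probability that one of them vanishes. We separate the shape of a
word from the choice of its generators, and pay only for some of the
generators.

A \emph{pattern} is a non-trivial cyclically reduced word
$w(x_1,\dots,x_s)$ whose multiplicities satisfy
$m_1\ge\dots\ge m_s\ge1$. Its length is $\ell=\sum m_j$. There are at most
$(2\ell)^\ell$ patterns of length $\ell$, and so at most $2(2L)^L$ of
length at most $L$. A shortest relation is cyclically reduced. Hence
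$\girth(G,d)<L$ implies that
\[
w(g_{i_1},\dots,g_{i_s})=1
\]
for some pattern $w$ of length less than $L$ and some distinct indices
$i_1,\dots,i_s$.

We will show that this forces an initial segment
$(g_{i_1},\dots,g_{i_j})$ into a set of measure much less than $k^{-j}$,
and then take the union bound over $i_1,\dots,i_j$ alone. In the same way,
a small subgraph is excluded from a random graph by excluding its densest
part \cite[Chapter 3]{JLR}.

Our upper bounds come from a second moment estimate.

\begin{lemma}\label{l:second}
Let $\pi$ be the proportion of $g\in G$ with $g^m=1$. For $1\le s\le k$,
\[
P\big(\girth(G,d)>ms\big)\le\pi^{-1}\lfloor k/s\rfloor^{-s}.
\]
\end{lemma}

\begin{proof}
Take $s$ disjoint blocks of $\lfloor k/s\rfloor$ indices, and consider the
products $u=g_{i_1}\cdots g_{i_s}$ with $i_j$ in the $j$th block. They are
uniform in $G$. They are also pairwise independent, since of any two, each
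contains a generator missing from the other. By Chebyshev's inequality, the
probability that none satisfies $u^m=1$ is at most the stated bound.
\end{proof}

\section{Random Cayley graphs of $S_n$}\label{sym}

As in \cite{GHSSV,Eb,EJ}, we expose random permutations along the walks
defined by a word. Permutations $\sigma_1,\dots,\sigma_s$ define a graph on
$\{1,\dots,n\}$, with an edge labelled $j$ from each $v$ to $v\sigma_j$. A
reduced word and a starting point define a walk $v_0,v_1,\dots$ in it. If
$b$ is the first time at which $v_b=v_a$ for some $a<b$, we call
$v_a,\dots,v_b$ the \emph{first cycle} of the walk. Since the word is
reduced, the first $b$ steps use distinct edges.

Throughout this section $n$ is large, and
\[
L=\frac{\eps\,n\log n}{100\log d}\le n^{1/2-\eps}\log n .
\]
Fix a pattern $w$ of length $\ell<L$ and a power of two $M$ with
$1\le M\le\ell$. Let $s_M$ be the number of $j$ with $m_j\ge M$. Call a
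label $j$, or an edge carrying it, \emph{light} if $M\le m_j<2M$. A
\emph{run} is a maximal subword of $w$ in the letters
$x_1^{\pm1},\dots,x_{s_M}^{\pm1}$. For a run $R$, let $A_R$ be the set of
starting points from which the walk along $R$ has a first cycle containing
a light edge. Put
\[
T_M=\frac{n s_M}{4\ell}+\frac{n}{2M\log_2n}.
\]
We call $(\sigma_1,\dots,\sigma_{s_M})$ \emph{bad for $(w,M)$} if
$\sum_R|A_R|\ge MT_M$. This can only happen when $s_M\ge1$.

\begin{lemma}\label{l:bad}
If $w(\sigma_1,\dots,\sigma_s)=1$, then $(\sigma_1,\dots,\sigma_{s_M})$ is
bad for $(w,M)$ for some $M$.
\end{lemma}

\begin{proof}
Each of the $n$ walks along $w$ is closed, and so has a first cycle. Let
$n_M$ count the walks for which the largest label $j$ on this cycle
satisfies $M\le m_j<2M$. Such a cycle lies within a run $R$, and it is the
first cycle of the part of the walk along $R$. Different walks enter $R$ at
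different points, so $\sum_R|A_R|\ge n_M$. Now $\sum_Mn_M=n$, while
$\sum_MMs_M\le2\ell$ gives $\sum_MMT_M\le n$. Thus $n_M\ge MT_M$ for some
$M$.
\end{proof}

\begin{lemma}\label{l:badprob}
Independent uniform permutations $\sigma_1,\dots,\sigma_{s_M}$ are bad for
$(w,M)$ with probability at most $d^{-2s_M}$.
\end{lemma}

\begin{proof}
Let $t=\lfloor n/(8M)\rfloor\ge n/(9M)$. For each run $R$ we make $t$
trials, each a walk along $R$ from an independent uniform starting point.
The trials are made in a fixed order. A trial \emph{succeeds} if it has a
first cycle containing a light edge used by no earlier trial. Let $N$ be
the number of successes.

First fix the permutations. A given light edge with label $j$ is used by
the earlier trials with probability at most $tm_j/n\le1/4$. Hence, if
$\sigma=(\sigma_1,\dots,\sigma_{s_M})$ is bad,
\begin{equation}\label{mean}
\E[N\mid\sigma]\ge\frac{3t}{4n}\sum_R|A_R|\ge\frac{T_M}{12}.
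\end{equation}

Now let the permutations be random. Expose those with $m_j\ge2M$ at once,
and expose each light edge when a trial first uses it. At most
$tm_j\le n/4$ edges with a light label $j$ are ever exposed. So a step that
exposes an edge arrives at any prescribed point with conditional
probability at most $4/(3n)$.

Consider a trial along $R$, and fix $0\le a<b\le|R|$. Call step $i$, where
$a<i\le b$, \emph{critical} if just before it is taken the following hold:
its edge is unexposed, and the walk from $v_a$ along the inverse of the
length $b$ prefix of $R$ can be followed through exposed edges for exactly
$b-i$ steps. The number of steps that can be followed does not decrease
with $i$. Therefore at most one step is critical.

Suppose the trial succeeds with first cycle $v_a,\dots,v_b$, and let $i$ be
the last step of this cycle that exposes an edge. The edges of the cycle
are distinct, so those of steps $i+1,\dots,b$ were exposed before step $i$.
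Thus step $i$ is critical, and it arrives at the point where the backward
walk from $v_a$ stops. This has probability at most $4/(3n)$.

Summing over $a$ and $b$, the trial succeeds with probability at most
$4|R|^2/(3n)$, whatever the outcome of the earlier trials. These bounds add
up, over all trials, to at most $\ell^2/(6M)$. Hence
$\E e^{\lambda N}\le\exp(e^\lambda\ell^2/(6M))$ for $\lambda>0$. Take
$\lambda=\eps\log n$. By \eqref{mean} and Jensen's inequality,
\[
P(\sigma\text{ is bad})
\le\exp\Big(\frac{n^\eps\ell^2}{6M}-\frac{\lambda T_M}{12}\Big)
\le\exp\Big(-\frac{\lambda ns_M}{48\ell}\Big)\le d^{-2s_M}.
\]
In the middle step the second term of $T_M$ absorbs the positive term,
because $n^\eps\ell^2=o(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sym}]
Sum the bound of Lemma \ref{l:badprob} over the patterns, the values of
$M$, and the at most $k^{s_M}$ choices of indices. By Lemma \ref{l:bad},
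\[
P\big(\girth(S_n,d)<L\big)\le2(2L)^L(\log_2n)\,d^{-1}=o(1).
\]
Since $L\ge\frac\eps{100}\log_{d-1}n!$ for large $n$, this is the lower
bound.

For the upper bound use Lemma \ref{l:second} with $m=1$, $\pi=1/n!$ and
$s=\lfloor\log n!/(\log d-3\log n)\rfloor+1$. Here $s\le n$, so
$\lfloor k/s\rfloor\ge d/n^2$ and $\lfloor k/s\rfloor^s\ge n\cdot n!$.
\end{proof}

\section{Random Cayley graphs of simple groups of Lie type}\label{lie}

To prove Theorem \ref{t:codim} we let a solution of $w=1$ go to infinity,
where a group element degenerates to a pair of Borel subgroups. The
relation becomes a closed polygon, with two Borel subgroups meeting at each
corner. We show that the polygon must turn through a total of at least
$|\Phi|$ (Section \ref{polygons}), and that the turning at each corner is
paid for by codimension (Section \ref{pfcodim}). Theorem \ref{t:lie} is
deduced in Section \ref{pflie}.

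\subsection{Closed polygons}\label{polygons}
Let $\fg$ be the Lie algebra of $\bG$, and let $\cB$ be the variety of
Borel subgroups. For $B\in\cB$ write $\fb$ and $\fn$ for the Lie algebras
of $B$ and of its unipotent radical, and similarly for $B'$. Define
\[
\delta(B,B')=\dim(\fn\cap\fn').
\]
Two Borel subgroups share a maximal torus. If $\ft$ is its Lie algebra,
then $\fb\cap\fb'=\ft\oplus(\fn\cap\fn')$, so
\begin{equation}\label{nil}
\text{an element of $\fb\cap\fb'$ lies in $\fn$ if and only if it lies in
$\fn'$.}
\end{equation}
If the relative position of $B$ and $B'$ has length $l$ in the Weyl group,
then $\delta(B,B')=\dim\cB-l$. The Bruhat decomposition therefore gives,
for every $B$ and $e$,
\begin{equation}\label{bruhat}
\codim\{B'\in\cB:\delta(B,B')\ge e\}\ge e.
\end{equation}

A \emph{side with ends $(B,B')$} is a subspace
$\Lambda\subset\fb\oplus\fb'$ such that, for $(\xi,\eta)\in\Lambda$, we
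have $\xi\in\fn$ if and only if $\eta\in\fn'$. Exchanging the two summands
turns it into a side $\Lambda^{-1}$ with ends $(B',B)$. For any subspaces
$\Lambda_1,\dots,\Lambda_n$ of $\fg\oplus\fg$, indexed modulo $n$, put
\[
H(\Lambda_1,\dots,\Lambda_n)=
\{(\xi_i)\in\fg^{\mathbb Z/n}:(\xi_{i-1},\xi_i)\in\Lambda_i
\text{ for all }i\}.
\]

\begin{lemma}\label{l:polygon}
If each $\Lambda_i$ is a side with ends $(B_i,B_i')$, then
\[
\dim H(\Lambda_1,\dots,\Lambda_n)\le r+\sum_{i\in\mathbb Z/n}
\delta(B_i',B_{i+1}).
\]
\end{lemma}

\begin{proof}
Every element of $H$ has $\xi_i\in\fb_i'\cap\fb_{i+1}$ for all $i$. Those
with $\xi_0\in\fn_1$ form a subspace of codimension at most $r$. For these,
the definition of a side gives $\xi_1\in\fn_1'$, and then \eqref{nil} gives
$\xi_1\in\fn_2$. Continuing around the polygon, we find
$\xi_i\in\fn_i'\cap\fn_{i+1}$ for every $i$.
\end{proof}

\subsection{The wonderful compactification}\label{wonderful}
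Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$, with simple roots
$\alpha_1,\dots,\alpha_r$. We use the wonderful compactification $X$ of
$\bG$, due to De Concini and Procesi \cite{DP} and, in arbitrary
characteristic, to Strickland \cite{Str}. The following facts can be found
in \cite[Section 6.1]{BK}.
\begin{itemize}
\item $X$ is a smooth projective variety containing $\bG$ as a dense open
subset. The action $(g_1,g_2)\cdot x=g_1xg_2^{-1}$ of $\bG\times\bG$
extends to $X$.
\item There is an open subset $X_0\cong U^-\times\mathbb A^r\times U$
meeting every orbit. The groups $U^-$ and $U$ act on it by left and right
multiplication on the outer factors, and $t\in T$ is the point
$(\alpha_1(t)^{-1},\dots,\alpha_r(t)^{-1})$ of $\mathbb A^r$.
\item The orbit $Y$ of $0\in\mathbb A^r$ is closed. It is equivariantly
isomorphic to $\cB\times\cB$, with $0$ corresponding to $(B,B^-)$.
\end{itemize}

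For $g\in\bG$ let $\Lambda(g)=\{(\Ad(g)\xi,\xi):\xi\in\fg\}$. The
description of $X$ by limits of these subspaces goes back to \cite{DP}. We
verify what we need, in all characteristics.

\begin{lemma}\label{l:limit}
The map $\Lambda$ extends to an equivariant morphism from $X$ to the
Grassmannian of $\fg\oplus\fg$. For $y=(B_1,B_2)\in Y$, the subspace
$\Lambda(y)$ is a side with ends $(B_1,B_2)$. A point of $X$ fixed by a
Borel subgroup of either factor of $\bG\times\bG$ lies in $Y$.
\end{lemma}

\begin{proof}
For $a\in\mathbb A^r$ and a positive root $\alpha=\sum n_i\alpha_i$, put
$a^\alpha=\prod a_i^{n_i}$. Let $\Lambda(a)$ be spanned by the diagonal of
$\ft\oplus\ft$ and the vectors
\[
(e_\alpha,\,a^\alpha e_\alpha),\qquad(a^\alpha e_{-\alpha},\,e_{-\alpha})
\qquad(\alpha>0),
\]
where the $e_\alpha$ are root vectors. This defines a morphism on
$\mathbb A^r$ that agrees with the earlier definition on $T$. By
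equivariance $\Lambda$ extends to $X_0$, and then to the translates of
$X_0$, which cover $X$. The space $\Lambda(0)$ is the sum of the diagonal
of $\ft\oplus\ft$ and $\fn\oplus\fn^-$, which proves the second assertion.

A point outside $Y$ can be translated to some $a\ne0$ in $\mathbb A^r$.
Suppose $a$ is fixed by $1\times T'$, for a maximal torus $T'$. If
$(\xi,\eta)\in\Lambda(a)$ and $t\in T'$, then
$(0,\Ad(t)\eta-\eta)\in\Lambda(a)$. So $T'$ acts trivially on the
subquotient
\[
\{\eta:(\xi,\eta)\in\Lambda(a)\text{ for some }\xi\}\,/\,
\{\eta:(0,\eta)\in\Lambda(a)\}
\]
of $\fg$. Its dimension is $r+2\,\#\{\alpha>0:a^\alpha\ne0\}>r$. This is
impossible, as the zero weight of $T'$ on $\fg$ has multiplicity $r$. The
argument for the other factor is the same.
\end{proof}

\subsection{Proof of Theorem \ref{t:codim}}\label{pfcodim}
Put $e_j=c_j-c_{j-1}$. The closure of $Z$ in $X^s$ need not meet $Y^s$. We
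get around this by writing each variable as a product $x_j=y_jz_j$. Let
$A_j$ be the closure in $X^{2j}$ of
\[
\{(y_1,z_1,\dots,y_j,z_j)\in\bG^{2j}:(y_1z_1,\dots,y_jz_j)\in Z_j\}.
\]
This set is isomorphic to $Z_j\times\bG^j$, so $A_j$ is irreducible of
codimension $c_j$. Let $A_0=W_0$ be a point.

\begin{lemma}\label{l:tower}
There are irreducible closed subvarieties $W_j\subset A_j\cap Y^{2j}$, for
$1\le j\le s$, such that $W_j$ projects onto $W_{j-1}$ and
\[
\codim_{Y^{2j}}W_j\le\codim_{Y^{2j-2}}W_{j-1}+e_j .
\]
\end{lemma}

\begin{proof}
The projection $A_j\to A_{j-1}$ is dominant and proper, hence surjective.
Let $E\subset X^2$ be any one of its fibres. Every component of $E$ has
codimension at most $e_j$ in $X^2$. Moreover $E$ is projective and stable
under the action $g\cdot(y,z)=(yg^{-1},gz)$ of $\bG$. By Borel's fixed
point theorem, $B$ fixes a point of $E$, and by Lemma \ref{l:limit} this
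point lies in $Y^2$. So $E\cap Y^2$ is not empty. As $X^2$ is smooth, it
follows that
\[
\dim(E\cap Y^2)\ge\dim Y^2-e_j.
\]
Given $W_{j-1}$, the variety $A_j\cap(W_{j-1}\times Y^2)$ thus maps onto
$W_{j-1}$ with all fibres of at least this dimension. One of its
irreducible components then maps onto $W_{j-1}$ and has dimension at least
$\dim W_{j-1}+\dim Y^2-e_j$. We take it for $W_j$.
\end{proof}

Let $W=W_s\subset Y^{2s}=\cB^{4s}$, and denote the coordinates by
$b_1,\dots,b_{4s}$. Thus $y_j=(b_{4j-3},b_{4j-2})$ and
$z_j=(b_{4j-1},b_{4j})$. Let $W^{(i)}\subset\cB^i$ be the projection of $W$
to the first $i$ coordinates, and put
\[
f_i=\codim W^{(i)}-\codim W^{(i-1)}\ge0 .
\]
Since $W^{(4j)}=W_j$, Lemma \ref{l:tower} says that
\begin{equation}\label{four}
f_{4j-3}+f_{4j-2}+f_{4j-1}+f_{4j}\le e_j.
\end{equation}

The functions $\delta(b_{i'},b_i)$ are upper semicontinuous and $W$ is
irreducible, so we can fix a point $b\in W$ at which all of them take their
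least values on $W$. If $i'<i$ and the least value is $e$, then by
\eqref{bruhat} every fibre of $W^{(i)}\to W^{(i-1)}$ has codimension at
least $e$ in $\cB$. Hence, at our point,
\begin{equation}\label{corner}
\delta(b_{i'},b_i)\le f_i\qquad(i'<i).
\end{equation}

The word $w(y_1z_1,\dots,y_sz_s)$ is cyclically reduced. Write it as
$u_1^{\eps_1}\cdots u_n^{\eps_n}$, where each $u_\nu$ is one of the $y_j$
or $z_j$ and $\eps_\nu=\pm1$. Consider the function
\[
\dim H\big(\Lambda(u_1)^{\eps_1},\dots,\Lambda(u_n)^{\eps_n}\big)
\]
on $X^{2s}$. It is upper semicontinuous, being the dimension of the kernel
of a map of vector bundles. On $\bG^{2s}$ the equations defining $H$ read
$\xi_{\nu-1}=\Ad(u_\nu^{\eps_\nu})\xi_\nu$, so the function equals
$\dim\fg$ wherever the word vanishes. It is therefore at least
$\dim\fg=r+|\Phi|$ on all of $A_s$, and in particular at $b$.

At $b$ the subspaces $\Lambda(u_\nu)^{\eps_\nu}$ are sides. Let
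$(B_\nu,B_\nu')$ be their ends; these are the two coordinates of $u_\nu$,
in an order given by $\eps_\nu$. Lemma \ref{l:polygon} yields
\[
|\Phi|\le\sum_{\nu\in\mathbb Z/n}\delta(B_\nu',B_{\nu+1}).
\]
Because the word is cyclically reduced, $B_\nu'$ and $B_{\nu+1}$ are
coordinates of $b$ with different indices. By \eqref{corner}, the $\nu$th
term is at most $f_i$, where $i$ is the larger index. Each of the indices
$4j-3,\dots,4j$ occurs in exactly $m_j$ terms. Using \eqref{four}, we
conclude that
\[
|\Phi|\le\sum_{j=1}^sm_j(f_{4j-3}+\dots+f_{4j})\le\sum_{j=1}^sm_je_j ,
\]
which is Theorem \ref{t:codim}. \qed

\subsection{Proof of Theorem \ref{t:lie}}\label{pflie}
From now on $C$ denotes a constant depending only on $\Phi$, not always the
same. Embed $\bG$ in an affine space by $g\mapsto(\Ad g,\Ad g^{-1})$, using
a Chevalley basis. The embedding is defined over $\mathbb Z$, so
$\deg\bG\le C$ in all characteristics. Here the degree of a closed set is
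the sum of the degrees of its irreducible components.

We use the standard forms of B\'ezout's inequality \cite{He,HS}. Degree is
submultiplicative in products, and does not increase on passing to the
closure of a linear projection. If $V'$ is cut out in $V$ by $N$
polynomials of degree at most $D$, then
$\deg V'\le D^{\min(N,\dim V)}\deg V$.

\begin{lemma}\label{l:count}
If $V\subset\bG^j$ is closed of codimension $c$, then a uniform element of
$G^j$ lies in $V$ with probability at most $C^jq^{-c}\deg V$.
\end{lemma}

\begin{proof}
We may take $F$ to be a standard Frobenius map, of exponent at most $q$,
composed with a graph automorphism or with one of the three exceptional
isogenies. So $F(g)=g$ is a system of equations of degree at most $Cq$, and
$|V\cap G^j|\le(Cq)^{\dim V}\deg V$. Now use $|G|\ge q^{\dim\bG}/C$.
\end{proof}

\begin{proof}[Proof of \eqref{lower}]
Let $L$ be the right side of \eqref{lower}, and let $t=L/|\Phi|$. Then
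\[
d^t/q=(\log q)^{-L},\qquad L\le\log q/\log\log q .
\]
We may assume $L>1$. Let $w$ be a pattern of length $\ell<L$ in $s$
letters. Its solution variety $V_w\subset\bG^s$ is cut out by
$(\dim\bG)^2$ equations of degree at most $\ell$, so
$\deg V_w\le C^s\ell^{(\dim\bG)^2}\le C^L$.

Let $Z$ be a component of $V_w$. We claim that $j<tc_j$ for some $j$.
Otherwise, with $m_{s+1}=0$, Theorem \ref{t:codim} and summation by parts
would give
\[
|\Phi|\le\sum_j(m_j-m_{j+1})c_j\le\frac1t\sum_j(m_j-m_{j+1})j
=\frac\ell t<|\Phi|.
\]
Fix such a $j$ for each $Z$, and note that $c_j\ge1$.

If $(g_{i_1},\dots,g_{i_s})\in Z$, then $(g_{i_1},\dots,g_{i_j})\in Z_j$.
By Lemma \ref{l:count}, the probability that the latter happens for some
distinct $i_1,\dots,i_j$ is at most
\[
d^jC^jq^{-c_j}\deg Z\le C^L(d^t/q)^{c_j}\deg Z
\le C^L(\log q)^{-L}\deg Z .
\]
Summing over the components and over the at most $2(2L)^L$ patterns gives
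\[
P\big(\girth(G,d)<L\big)\le\Big(\frac{CL}{\log q}\Big)^L
\le\Big(\frac C{\log\log q}\Big)^L=o(1). \qedhere
\]
\end{proof}

The relations that match this bound are $h$th powers.

\begin{lemma}\label{l:coxeter}
The proportion of $g\in G$ with $g^h=1$ is at least $q^{-r}/C$.
\end{lemma}

\begin{proof}
Lift $F$ to the simply connected cover $\tilde\bG$, and recall that the
image of $\tilde\bG^F$ lies in $G$. Let $\tilde T$ be an $F$-stable maximal
torus in an $F$-stable Borel subgroup, and let $x\in N(\tilde T)$ represent
a Coxeter element $c$ of the Weyl group.

The map $1-c$ takes the weight lattice onto the root lattice. Hence the
fixed points of $c$ on $\tilde T$, among them $x^h$, are central in
$\tilde\bG$. Hence also $1-c$ is surjective on $\tilde T$, so all
representatives of $c$ are conjugate. All Coxeter elements are conjugate
and $F$ permutes the simple reflections, so the class of $x$ is $F$-stable.
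By the Lang--Steinberg theorem it contains an $F$-fixed element, whose
image $g\in G$ satisfies $g^h=1$.

The element $x$ lies in Steinberg's cross-section of the regular classes
\cite[Theorem 1.4]{St}, so the centralizer of $g$ in $\bG$ has dimension
$r$. This centralizer is cut out in $\bG$ by linear equations. Lemma
\ref{l:count} now gives $|C_G(g)|\le Cq^r$, and the conjugates of $g$
supply the required elements.
\end{proof}

\begin{proof}[Proof of \eqref{upper}]
Put $\lambda=\log d-2\log\log q\ge\log\log q$ and
$s=\lfloor r\log q/\lambda\rfloor+1$. Then $s=o(\log q)$, so for large $q$
we have $\lfloor k/s\rfloor\ge d/\log q=e^\lambda\log q$. It follows that
$\lfloor k/s\rfloor^s\ge q^r\log q$. By Lemmas \ref{l:second} and
\ref{l:coxeter}, with probability at least $1-C/\log q$ the girth is at
most $hs\le|\Phi|\log q/\lambda+h$.
\end{proof}

The last assertion of Theorem \ref{t:lie} follows from \eqref{lower} and
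\eqref{upper}, because $|\Phi|\log q=\frac h{h+1}\log|G|+O(1)$.

\section{Fixed degree}\label{fixed}

Theorem \ref{t:codim} holds for all words. The degree has to be large only
so that the number of patterns is negligible beside the number of ways to
choose the generators. When $d$ is fixed, nearly all the information in a
word is in its pattern. One would then need to show that few distinct
subvarieties of small codimension arise from words of a given length. We
have not been able to do this, but we expect the answer to be unchanged.

\begin{conjecture}
For every fixed even $d\ge4$ and every Lie type, a.a.s.
$\girth(G(q),d)=\big(\frac h{h+1}+o(1)\big)\log_{d-1}|G(q)|$ as
$q\to\infty$.
\end{conjecture}

\end{document}
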